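\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphcor}[alphthm]{Corollary}
\newtheorem{keypoint}{Key point}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\prdiv}{div}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
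\newcommand{\sF}{\mathscr{F}}
\setlist[enumerate]{label=$(\roman*)$}

\begin{document}

\title{Termination of flips over excellent $\QQ$-schemes and analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sequence of log canonical flips with rational boundary
terminates for four-dimensional schemes projective over an excellent
$\QQ$-scheme with a dualizing complex, and for five-dimensional ones that are
not contracted to a point of the base. The same holds locally over complex and
rigid analytic spaces. In arbitrary dimension $n$, we deduce termination over a
base of positive dimension from termination for complex projective klt pairs of
dimension at most $n-1$. For the proof, we show unconditionally that
termination can be tested at the local rings of the base, and we extend the
lower semicontinuity of minimal log discrepancies and the ascending chain
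condition for log canonical thresholds to klt pairs on excellent $\QQ$-schemes.
\end{abstract}

\maketitle

\section{Introduction}

By \cite{BCHM10}, flips of complex klt pairs exist, and the minimal model
program with scaling terminates when the boundary is big. These results are now
available for projective morphisms of complex analytic spaces
\cite{Fuj22a,DHP24} and, by work of Lyu and Murayama \cite{LM}, for excellent
$\QQ$-schemes and non-Archimedean analytic spaces. The termination conjecture
predicts that neither scaling nor bigness is needed. Its basic form is the
following.

\begin{itemize}
\item[$(\mathrm{T}_n)$] \emph{Every sequence of flips of a complex projective
$\QQ$-factorial klt pair of dimension at most $n$ with rational boundary is
finite.}
\end{itemize}

The statement $(\mathrm{T}_3)$ is due to Kawamata \cite{Kaw92}, and
$(\mathrm{T}_4)$ is a special case of the main theorem of the recent preprint
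\cite{OAI26}.

In this paper we show that the termination problem for excellent $\QQ$-schemes
reduces to this basic form, with a gain of one dimension unless the base is a
point. By a \textsl{base scheme} we mean a separated excellent Noetherian
$\QQ$-scheme with a dualizing complex.

\begin{alphthm}[Termination over excellent bases]\label{thm:main}
Let $n\ge1$ and assume $(\mathrm{T}_{n-1})$. Let $\pi\colon X\to Z$ be a
projective morphism from a normal integral scheme to a base scheme, and let
$(X,\Delta)$ be a log canonical pair with rational boundary. Suppose that
\begin{enumerate}
\item $\dim(X)\le n-1$, or
\item $\dim(X)=n$ and $\pi(X)$ is not a point.
\end{enumerate}
Then every sequence of $(K_X+\Delta)$-flips and divisorial contractions over
$Z$ is finite. In particular, this holds unconditionally if $\dim(X)\le4$, or
if $\dim(X)=5$ and $\pi(X)$ is not a point.
\end{alphthm}

We do not assume $\QQ$-factoriality or pseudoeffectivity, and the contractions
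need not be extremal; see Definition \ref{def:step}. The theorem says nothing
about $(\mathrm{T}_5)$ itself, and we do not treat real boundaries.

\begin{alphcor}\label{cor:analytic}
Assume $(\mathrm{T}_{n-1})$, which holds for $n\le5$. Let $\pi\colon X\to Z$ be
a projective morphism of complex analytic spaces, or of rigid analytic spaces
over a field of characteristic zero. Let $X$ be normal and irreducible, let
$(X,\Delta)$ be log canonical with rational boundary, and suppose that $(i)$ or
$(ii)$ above holds. Then, in any sequence of $(K_X+\Delta)$-flips and
divisorial contractions over $Z$, all but finitely many are isomorphisms over a
given compact subset (resp.\ affinoid subdomain) of $Z$. The same holds over
the germ of a complex space at a point, where the base may be shrunk at every
step.
\end{alphcor}

For excellent schemes, termination without scaling had been studied in dimension
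at most three (see \cite{BMPSTWW}), and we know of no earlier result in higher
dimension. For varieties, Hashizume \cite{Has26} recently removed the scaling
for klt pairs with big boundary. The work closest to ours is the preprint
\cite{MRC26} on projective generalized pairs. It treats flips over a curve by
reducing to finitely many fibers and then using log canonical thresholds of
those fibers.

\subsection{Key points in the proof of Theorem \ref{thm:main}}
An infinite sequence of flips over $\CC[[t_1,\ldots,t_r]]$ need not be defined
over a ring of finite type, so we cannot just spread it out. Our argument rests
on three points.

\begin{keypoint}
Termination can be checked one point of the base at a time.
\end{keypoint}

Infinitely many flips could a priori occur over infinitely many different
points of $Z$. We exclude this in every dimension.

\begin{alphthm}[Termination is local on the base]\label{thm:locality}
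Let $(X,\Delta)$ be a klt pair with rational boundary that is projective over a
base scheme $Z$. A sequence of $(K_X+\Delta)$-flips and divisorial contractions
over $Z$ is finite if, for each $z\in Z$, all but finitely many of them are
isomorphisms over $\Spec(\cO_{Z,z})$.
\end{alphthm}

The proof is a relative version of Shokurov's argument \cite{Sho04}, which
deduces termination from the semicontinuity and the ascending chain condition
(ACC) for minimal log discrepancies. The local hypothesis replaces the ACC, and
sections of an $\ell$-adic sheaf on the base replace homology groups. Compare
\cite[Proposition 2.5]{MRC26} for the case of a curve.

\begin{keypoint}
Although the sequence cannot be algebraized, each singularity in it has an
algebraic model with the same numerical invariants.
\end{keypoint}

We construct these models with Popescu's theorem; Hacon and Wang use a similar
construction for analytic germs \cite[\S4]{HW26}. They allow us to transfer the
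theorems of Landi \cite{Lan26} and of Hacon--M\textsuperscript{c}Kernan--Xu
\cite{HMX14}.

\begin{alphthm}\label{thm:invariants}
Consider klt pairs $(X,\Delta)$ with rational boundary, where $X$ is a normal
integral base scheme.
\begin{enumerate}
\item The function $x\mapsto\mld_x(X,\Delta)-\dim(\cO_{X,x})$ is lower
semicontinuous on $X$.
\item Fix $n$ and a set $I\subseteq[0,1]$ satisfying the descending chain
condition (DCC). The thresholds $\lct_x(X,\Delta;H)$, where
$\dim(\cO_{X,x})\le n$, the coefficients of $\Delta$ lie in $I$, and $H$ is an
effective Cartier divisor through $x$, satisfy the ACC.
\end{enumerate}
\end{alphthm}

For complex analytic spaces, $(ii)$ is due to Fujino \cite{Fuj22b}.

\begin{keypoint}
Over a local ring of positive dimension, all flipping loci meet a fixed
principal divisor.
\end{keypoint}

We can therefore use Birkar's method \cite{Bir07} of increasing the coefficient
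of this divisor and applying special termination. The resulting pairs are log
canonical only near the flipping loci. To lift the flips to dlt models in this
situation, we use the form of scaling that contracts whole faces
\cite{Kol21,VP,LM}. Its steps are canonical, and so they glue with the identity
over the remaining locus.

\subsection*{Outline}
In \S\ref{sect:steps} we define steps and construct the lifts. We prove Theorem
\ref{thm:invariants} in \S\ref{sect:models} and Theorem \ref{thm:locality} in
\S\ref{sect:locality}. Special termination is proved in \S\ref{sect:special}
and applied over local rings in \S\ref{sect:local}. We deduce Theorem
\ref{thm:main} and Corollary \ref{cor:analytic} in \S\ref{sect:proofs}.

\subsection*{Notation and conventions}
Termination may be checked on a finite open cover of $Z$, so we always take $Z$
affine. A separated scheme of finite type over a base scheme is again a base
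scheme, and its canonical divisor is defined by the exceptional pullback of the
dualizing complex. Projective log resolutions exist and can be chosen to be
isomorphisms over the simple normal crossing (snc) locus \cite{Tem18}.

From now on, a \textsl{pair} $(X,B)$ consists of a normal integral base scheme
$X$ and a $\QQ$-Weil divisor $B$ with \emph{arbitrary} coefficients such that
$K_X+B$ is $\QQ$-Cartier. When we call a pair lc, dlt or klt on an open set,
this includes that $B$ is effective there. We write $a(E,X,B)$ for the
\emph{log} discrepancy of a divisor $E$ over $X$. For a scheme point $x$, the
number $\mld_x(X,B)$ is the infimum of $a(E,X,B)$ over divisors with center
$\overline{\{x\}}$; it is $0$ if $x$ is the generic point. We compare
$\QQ$-Cartier divisors on different models by pulling them back to a common
one, and we use the negativity lemma as in \cite[\S5]{LM}.

\section{Steps of the minimal model program}\label{sect:steps}

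\subsection{Steps}
We need a notion of flip that is stable under localization and field extension.

\begin{definition}[cf.\ \cite{Kol21}]\label{def:step}
Let $(X,B)$ be a pair projective over $Z$. A \textsl{step} over $Z$ is a
diagram
\[
X\xrightarrow{\ f\ }Y\xleftarrow{\ f^+\ }X^+
\]
of birational morphisms of normal integral projective $Z$-schemes such that
$-(K_X+B)$ is $f$-ample, $f^+$ contracts no divisor, and $K_{X^+}+B^+$ is
$\QQ$-Cartier and $f^+$-ample. Here $B^+$ is the birational transform of $B$.
The \textsl{center} $P\subseteq Y$ is the closed set over which $f$ is not an
isomorphism. We call $\Sigma=f^{-1}(P)$ the \textsl{locus} of the step, and put
$\Sigma^+=(f^+)^{-1}(P)$. The step is \textsl{trivial} if $P=\emptyset$.

A sequence of steps $X_i\to Y_i\leftarrow X_{i+1}$ \textsl{terminates} if all
but finitely many of them are trivial. It \textsl{takes place in} an open set
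$U_0\subseteq X_0$ if $\Sigma_i\subseteq U_i$ for all $i$, where
$U_{i+1}=(f_i^+)^{-1}(f_i(U_i))$. It is a \textsl{klt} (resp.\ \textsl{dlt})
\textsl{sequence} if it takes place in an open set on which $(X_0,B_0)$ is klt
(resp.\ dlt).
\end{definition}

Flips and divisorial contractions are steps. Adding a rational multiple of a
principal divisor to $B$ does not change the steps.

\begin{lemma}[cf.\ {\cite[Lemma 3.38]{KM98}}]\label{lem:monotone}
For a step as above, $f^+$ is an isomorphism over $Y-P$. On a common model, the
divisor $G=(K_X+B)-(K_{X^+}+B^+)$ is effective, and its support is the preimage
of $P$. Thus
\[
a(E,X,B)\le a(E,X^+,B^+)
\]
for all $E$, with strict inequality exactly when the center of $E$ on $Y$ lies
in $P$.
\end{lemma}

\begin{proof}
Over $Y-P$, the divisor $K_{X^+}+B^+$ is both $f^+$-ample and a pullback. Hence
$f^+$ is an isomorphism there and $G$ vanishes there. Let $r\colon W\to Y$ be a
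normal projective common model. Since $G$ is $r$-exceptional and $-G$ is
$r$-semi-ample, $G$ is effective by the negativity lemma. For sufficiently
divisible $m$, the ideal $r_*\cO_W(-mG)\subseteq\cO_Y$ generates $\cO_W(-mG)$,
so $\Supp(G)$ is a union of fibers of $r$. Every fiber over $P$ contains a
curve on which $G$ is negative.
\end{proof}

It follows that if a sequence takes place in $U_0$ and $(X_0,B_0)$ is lc, dlt
or klt on $U_0$, then so is $(X_i,B_i)$ on $U_i$.

\begin{lemma}\label{lem:unique}
Consider a step as above and a projective birational morphism $X'\to X$ with
$(X',B')$ crepant to $(X,B)$. Let $(X',B')\dashrightarrow(X'',B'')$ be a finite
sequence of steps over $Y$ such that $K_{X''}+B''$ is nef over $Y$. Then
$(X'',B'')\dashrightarrow(X^+,B^+)$ is a crepant morphism. If the given step is
nontrivial, then so is one of the steps in the sequence.
\end{lemma}

\begin{proof}
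On a common model, write
\[
K_X+B=(K_{X''}+B'')+G''=(K_{X^+}+B^+)+G .
\]
The divisors $G''$ and $G$ are effective, and they are exceptional over $X''$
and $X^+$, respectively. The negativity lemma over $X^+$ gives $G''\ge G$, and
over $X''$ it gives $G\ge G''$. Hence $K_{X''}+B''$ is semi-ample over $Y$ with
ample model $X^+$. If $P\ne\emptyset$, then $G''=G\ne0$.
\end{proof}

\subsection{Scaling over a birational base}
We use the following special cases of results of Lyu and Murayama.

\begin{theorem}[{\cite[\S11 and Theorem B]{LM}}]\label{thm:lm}
Let $X\to Y$ be a projective birational morphism to an integral base scheme,
let $(X,\Gamma)$ be klt, and put $D=K_X+\Gamma$. Let $A$ be a $\QQ$-Cartier
divisor that is ample over $Y$.
\begin{enumerate}
\item If $D$ is not nef over $Y$, then the least $\lambda$ for which
$D+\lambda A$ is nef over $Y$ is rational, and $D+\lambda A$ is semi-ample over
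$Y$.
\item If $Y$ is affine and $kD$, $kA$ are Cartier, then
$\bigoplus_{a,b\ge0}H^0\bigl(X,kaD+kb(D+A)\bigr)$ is a finitely generated
$\cO(Y)$-algebra.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:scaling}
Let $X\to Y$ be a projective birational morphism to an integral base scheme,
and let $(X,\Gamma)$ be a pair. Let $P\subseteq U\subseteq Y$ with $P$ closed
in $Y$ and $U$ open. Suppose that $(X,\Gamma)$ is klt over $U$ and that
$K_X+\Gamma$ is numerically trivial over $Y-P$. Then there is a finite sequence
of steps over $Y$, with loci lying over $P$, after which the log canonical
divisor is nef over $Y$.
\end{proposition}

\begin{proof}
Put $D=K_X+\Gamma$, and choose $A$ such that $A$ and $D+A$ are ample over $Y$.
Set $X^0=X$ and $\lambda_0=1$. We construct models $X^j$, isomorphic to $X$
over $Y-P$, and positive rational numbers $\lambda_0>\lambda_1>\cdots$ with the
following property: the transforms $D^j$ and $A^j$ are $\QQ$-Cartier, and
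$D^j+tA^j$ is ample over $Y$ for $t$ slightly smaller than $\lambda_j$.

We stop if $D^j$ is nef over $Y$. Otherwise, let $\lambda_{j+1}>0$ be least such
that $L=D^j+\lambda_{j+1}A^j$ is nef over $Y$. The divisor $D^j+tA^j$ is ample
over $Y-P$ for all $t>0$, so this threshold can be computed over $U$. Apply
Theorem \ref{thm:lm}$(i)$ over $U$, with an ample divisor of the form
$D^j+tA^j$. We find that $\lambda_{j+1}$ is rational and that $L$ is semi-ample
over $U$, hence over $Y$. Let $h\colon X^j\to T$ be the contraction it defines.
It is an isomorphism over $Y-P$ but not everywhere, and $-D^j$ is $h$-ample.

For divisible $k$, the algebra $\bigoplus_m h_*\cO(mkD^j)$ is of finite type, by
Theorem \ref{thm:lm}$(ii)$ over $U$ and trivially over $Y-P$. By the negativity
lemma it equals $\bigoplus_m\cO_T(mk\,h_*D^j)$. Its relative Proj $X^{j+1}$ is
therefore normal and small over $T$, and $D^{j+1}$ is ample over $T$
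\cite[Lemma 6.2]{KM98}. This is a step. Since $D^{j+1}+\lambda_{j+1}A^{j+1}$ is
the pullback of a divisor on $T$ that is ample over $Y$, the required property
holds for $j+1$.

Suppose the process is infinite. Then infinitely many steps are nontrivial over
some affine open subset of $U$, and we restrict to it. Let $R$ be the algebra in
Theorem \ref{thm:lm}$(ii)$, and say that elements of degree $(a,b)\neq(0,0)$
have \textsl{slope} $b/(a+b)$. As in \cite[\S4]{ELMNP06}, for a divisor $E$ over
$X$ and rational $t\in[0,1]$, let $o_E(t)$ be the infimum of
$\ord_E(s)/k(a+b)$ over nonzero $s$ of slope $t$. Fix finitely many homogeneous
generators of $R$. The graph of $o_E$ is the lower boundary of the convex hull
of the points given by these generators. Hence $o_E$ is affine between
consecutive slopes of generators.

On the other hand, put $G_i=D^{i-1}-D^i$. For $\lambda_{j+1}\le t\le\lambda_j$
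we have
\[
D+tA=(D^j+tA^j)+\sum_{i=1}^j(1-t/\lambda_i)\,G_i .
\]
The first term is semi-ample, and the sum is effective and exceptional over
$X^j$. Thus $o_E(t)=\sum_{\lambda_i>t}(1-t/\lambda_i)\ord_E(G_i)$. If
$\ord_E(G_i)>0$, then $o_E$ is not affine near $\lambda_i$. So infinitely many
$\lambda_i$ are slopes of generators, a contradiction.
\end{proof}

\section{Algebraic models of singularities}\label{sect:models}

In this section we deduce Theorem \ref{thm:invariants} from its counterpart for
varieties.

\begin{theorem}[{\cite[Theorem 1.1]{Lan26}; \cite[Theorem 1.1]{HMX14}}]
\label{thm:varieties}
For a klt pair $(X,\Delta)$ on a complex variety, the function
$x\mapsto\mld_x(X,\Delta)$ is lower semicontinuous on closed points. Moreover,
Theorem \ref{thm:invariants}$(ii)$ holds for closed points of complex
varieties.
\end{theorem}

Let $(X,\Delta)$ be klt, and put
\[
\mu(x)=\mld_x(X,\Delta)-\dim(\cO_{X,x}).
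\]
Choose a log resolution $W\to X$ with crepant divisor $\Delta_W=\sum b_jE_j$.
For $w\in W$ we have
$\mld_w(W,\Delta_W)=\dim(\cO_{W,w})-\sum_{E_j\ni w}b_j$. If $w$ lies over $x$,
the dimension formula gives
$\dim(\cO_{W,w})=\dim(\cO_{X,x})-\trdeg(\kappa(w)/\kappa(x))$. Write
$E_J^\circ$ for the set of points lying on exactly the $E_j$ with $j\in J$. Then
\begin{equation}\label{eq:mu}
\mu(x)=-\max_J\Bigl(\dim(E_J^\circ\cap W_x)+\sum_{j\in J}b_j\Bigr),
\end{equation}
where $J$ ranges over the sets with $E_J^\circ\cap W_x\neq\emptyset$. The
formula remains valid if the regular divisors $E_j$ are disconnected. It shows
that $\mu$ is constructible with finitely many values, and that $\mu(x)$ depends
only on the geometric fiber over $x$, its intersections with the $E_j$, and the
$b_j$.

By \eqref{eq:mu} and the Lefschetz principle, Theorem \ref{thm:varieties}
implies that $\mu$ is lower semicontinuous on varieties over any field of
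characteristic zero. Likewise, the thresholds at closed points of such
varieties are those that occur over $\CC$.

\begin{proof}[Proof of Theorem \ref{thm:invariants}]
Since $\mu$ is constructible, for $(i)$ it suffices to show that
$\mu(x)\le\mu(x')$ whenever $x'$ specializes to $x$. For both statements we may
thus assume that $X$ is local with closed point $x$, say of dimension $n$.
Choose $W$ so that the pullback of $H$ has the form $\sum h_jE_j$; for $(i)$,
take $H=0$. The completion of $X$ is normal, and it is faithfully flat over $X$
with geometrically regular fibers. Log resolutions and crepant divisors pull
back to it. By \eqref{eq:mu}, we may assume that $X$ is complete. Choose a
finite surjective morphism $X\to\Spec(R)$, where $R=k[[t_1,\ldots,t_n]]$. For
divisible $m$, the sheaf $\omega_{W/R}^{\otimes m}(m\Delta_W)$ is trivial.

\smallskip\noindent\textbf{Step 1.} \emph{Spreading out the resolution.}
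By Popescu's theorem \cite{Pop86}, $R$ is a filtered colimit of local rings $S$
that are essentially smooth over $k[t_1,\ldots,t_n]$, with local maps $S\to R$.
Embed $W$ in $\PP^N_R$. Since $W$ is regular, it is locally defined by $N$
equations. By \cite[\S8]{EGAIV3}, for large $S$ it is the pullback of a closed
subscheme $\cW\subseteq\PP^N_S$ that is locally defined by $N$ equations, and
each $E_j$ is the pullback of the zero scheme $\cE_j$ of a section of an
invertible sheaf on $\cW$. The closed fibers of $\cW$ and $W$ coincide.

The map $\widehat S\to R$ is a surjection of regular local rings, so its kernel
is generated by part $y_1,\ldots,y_r$ of a regular system of parameters. Let $w$
be a closed point of $\cW$. In the completed local ring of $\PP^N_S$ at $w$,
which has dimension $n+r+N$, the $y_i$ and the $N$ equations define a regular
quotient of dimension $n$. Since $\sum E_j$ is snc, we conclude that
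\begin{equation}\label{eq:parameters}
\begin{minipage}{0.85\textwidth}
the $y_i$, the $N$ equations, and the equations of the $\cE_j$ through $w$ form
part of a regular system of parameters.
\end{minipage}
\end{equation}
Thus $\cW$ is regular of dimension $n+r=\dim(S)$, and $\sum\cE_j$ is snc. The
closed fiber is connected, so $\cW$ is integral. The fiber over the image of the
generic point of $\Spec(R)$ is finite and nonempty. Hence $\cW\to\Spec(S)$ is
generically finite, and it is surjective for dimension reasons.

By the adjunction formula, $\omega_{\cW/S}$ pulls back to $\omega_{W/R}$. Put
$\Delta_\cW=\sum b_j\cE_j$. After enlarging $S$, we may assume that
\begin{equation}\label{eq:trivial}
\omega_{\cW/S}^{\otimes m}(m\Delta_\cW)\cong\cO_\cW
\qquad\text{and}\qquad
\cO_\cW\Bigl(\sum h_j\cE_j\Bigr)\cong\cO_\cW .
\end{equation}
If $E_j$ is exceptional over $X$, then some regular sequence $u_1,u_2\in R$
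vanishes on it. Enlarging $S$ again, we may assume that $u_1,u_2$ come from
elements of $S$ that vanish on $\cE_j$. These generate an ideal of height two in
$S$, because $\dim(R/(u_1,u_2))=n-2$. Therefore every component of $\cE_j$ has
positive-dimensional fibers over $\Spec(S)$.

Let $\cW\to\cX\to\Spec(S)$ be the Stein factorization, and let $\Delta_\cX$ be
the pushforward of $\Delta_\cW$. Then $\cX$ is the spectrum of a local ring of a
normal $k$-variety, and $\cW\to\cX$ is birational. The coefficients of
$\Delta_\cX$ are among those of $\Delta$. By \eqref{eq:trivial},
$(\cX,\Delta_\cX)$ is a klt pair with crepant log resolution
$(\cW,\Delta_\cW)$.

\smallskip\noindent\textbf{Step 2.} \emph{Proof of $(i)$.}
A geometric fiber of $W\to X$ is a connected component of a geometric fiber of
$W\to\Spec(R)$. It is therefore a geometric fiber of $\cW\to\cX$. By
\eqref{eq:mu}, $\mu(x')$ is the value of $\mu$ at some point of $\cX$, and
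$\mu(x)$ is its value at the closed point of $\cX$. So $\mu(x)\le\mu(x')$ by the
case of varieties.

\smallskip\noindent\textbf{Step 3.} \emph{Proof of $(ii)$.}
We must cut the dimension back to $n$. Choose $y_i'\in S$ congruent to $y_i$
modulo the square of the maximal ideal. Put $S'=S/(y'_1,\ldots,y'_r)$, and let
$W'$ and $E_j'$ be the pullbacks of $\cW$ and $\cE_j$ to $S'$. Statement
\eqref{eq:parameters} still holds for the $y_i'$. Hence $W'$ is regular and
integral of dimension $n$, and $\sum E'_j$ is snc. The morphism
$W'\to\Spec(S')$ is surjective, so it is generically finite. Each $E_j'$ is
nonempty, since $E_j$ meets the closed fiber. If $E_j$ is exceptional, then
$E_j'\to\Spec(S')$ is nowhere quasi-finite, because this holds for
$\cE_j\to\Spec(S)$.

As in Step 1, the Stein factorization and \eqref{eq:trivial} now give a klt pair
at a closed point of an $n$-dimensional $k$-variety, with coefficients in $I$,
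together with an effective Cartier divisor. Its log canonical threshold is
$\min_{h_j>0}(1-b_j)/h_j=\lct_x(X,\Delta;H)$. The claim follows from Theorem
\ref{thm:varieties}.
\end{proof}

\section{Termination is local on the base}\label{sect:locality}

The following lemma takes the place of the count of cycle classes in
\cite{Sho04}.

\begin{lemma}\label{lem:cycles}
Let $V$ be a Noetherian $\QQ$-scheme and let $d\ge0$. For $i\ge0$, let
$p_i\colon M_i\to V$ be projective. Suppose we are given closed subsets
$N_i\subseteq M_i$ and $N_i^+\subseteq M_{i+1}$ and $V$-isomorphisms
$M_i-N_i\cong M_{i+1}-N_i^+$. If all fibers of all $N_i^+\to V$ have dimension
less than $d$, then only finitely many $N_i\to V$ have a fiber of dimension at
least $d$.
\end{lemma}

\begin{proof}
Put $\sF_i=R^{2d}p_{i*}\QQ_\ell(d)$. By the finiteness and proper base change
theorems \cite[Expos\'es XII and XIV]{SGA4}, \cite[Expos\'e VI]{SGA5}, this
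sheaf is constructible, and its stalks are the cohomology groups of the
geometric fibers. In particular $H^0(V,\sF_0)$ is finite-dimensional, because a
section is determined by one stalk on each of finitely many connected strata.

Let $q_i\colon M_i-N_i\to V$ be the restriction of $p_i$. The sheaf
$R^{2d}q_{i!}\QQ_\ell(d)$ maps to both $\sF_i$ and $\sF_{i+1}$. The second map
is an isomorphism, since the fibers of $N_i^+$ have no cohomology in degrees
$2d-1$ and $2d$. We obtain maps $\theta_i\colon\sF_{i+1}\to\sF_i$. A section of
$\sF_i$ can be integrated over a $d$-dimensional subvariety $C$ of a geometric
fiber of $p_i$. By construction, the integral of $\theta_i(\psi)$ over $C$ is
zero if $C\subseteq N_i$. Otherwise it equals the integral of $\psi$ over the
birational transform of $C$.

Choose $L_j$ ample on $M_j$ over $V$, and set
\[
\varphi_j=\theta_0\theta_1\cdots\theta_{j-1}\bigl(c_1(L_j)^d\bigr)\in
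H^0(V,\sF_0).
\]
Let $J$ be the set of $i$ for which a geometric fiber of $N_i$ contains a
$d$-dimensional subvariety. By the hypothesis on the $N_k^+$, such a subvariety
is the birational transform of a subvariety $C_i$ of a geometric fiber of $p_0$.
The integral of $\varphi_j$ over $C_i$ is positive for $j=i$ and zero for $j>i$.
Hence the $\varphi_i$ with $i\in J$ are linearly independent, and $J$ is finite.
\end{proof}

We prove Theorem \ref{thm:locality} in the following form.

\begin{theorem}\label{thm:localitysteps}
Consider a klt sequence of steps over $Z$, and let $Q_i\subseteq Z$ be the image
of $\Sigma_i$. If every point of $Z$ lies in only finitely many $Q_i$, then the
sequence terminates.
\end{theorem}

\begin{proof}
We may assume that $Z$ is integral and that $X_0\to Z$ is surjective, with
generic fiber of dimension $e$. Let $U_i$ be as in Definition \ref{def:step},
and let $\mu_i$ be the function $\mu$ on $U_i$. For $x\in U_i$ over $z\in Z$,
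put $d(x)=\trdeg(\kappa(x)/\kappa(z))$ and
\[
\nu_i(x)=\mu_i(x)-d(x)=\mld_x(X_i,B_i)-\dim(\cO_{Z,z})-e .
\]
The second equality is the dimension formula. Each $\nu_i$ takes finitely many
values. Applying Lemma \ref{lem:monotone} to a divisor that computes a minimal
log discrepancy, we obtain:
\begin{equation}\label{eq:nu}
\begin{minipage}{0.85\textwidth}
for every $x^+\in\Sigma_i^+$ there is $x\in\Sigma_i$ over the same point of $Z$
with $\nu_i(x)<\nu_{i+1}(x^+)$.
\end{minipage}
\end{equation}

Suppose the sequence does not terminate. Let $V\subseteq Z$ be a minimal closed
subset that meets infinitely many $Q_i$. It is irreducible, and its generic
point lies in only finitely many $Q_i$. After dropping finitely many steps,
every $V_i=V\cap Q_i$ is a proper closed subset of $V$. By minimality, each
$V_i$ meets only finitely many $V_j$.

Let $\Lambda$ be the finite set of values of $\nu_0$. For $i$ with
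$V_i\ne\emptyset$, consider the values of $\nu_i$ at the points of $\Sigma_i$
over $V$. Let $\alpha_i$ be the least of them, and let $\beta_i$ be the least
one that lies in $\Lambda$, or $\infty$ if there is none. Then
$\alpha_i\le\beta_i$.

Take a point of $\Sigma_i$ over some $z\in V$ at which $\alpha_i$ is attained,
and follow it backward through the sequence. If the current point on $X_{k+1}$
is not in $\Sigma_k^+$, it corresponds to a point of $X_k$ with the same value.
If it is in $\Sigma_k^+$, use \eqref{eq:nu} to replace it by a point of
$\Sigma_k$ over $z$ with a smaller value. The last replacement, or the original
point if there is none, has its value in $\Lambda$. Thus there is $i'\le i$ with
\[
\beta_{i'}\le\alpha_i\qquad\text{and}\qquad V_{i'}\cap V_i\ne\emptyset .
\]
The second condition forces $i'\to\infty$ as $i\to\infty$. Hence
$\alpha=\liminf\beta_i$ belongs to $\Lambda$. After dropping finitely many more
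steps, we have $\alpha_i\ge\alpha$ for all $i$, with equality infinitely often.

Choose $d$ such that infinitely many $\Sigma_i$ contain a point $x$ over $V$
with $\nu_i(x)=\alpha$ and $d(x)=d$. Set
\[
M_i=\{x\in X_i\times_ZV \mid x\notin U_i\ \text{or}\ \mu_i(x)\le\alpha+d\}.
\]
This set is closed by Theorem \ref{thm:invariants}$(i)$, and we give it the
reduced structure. Put $N_i=M_i\cap\Sigma_i$ and
$N_i^+=M_{i+1}\cap\Sigma_i^+$, so that $M_i-N_i\cong M_{i+1}-N_i^+$. A point
$x^+\in N_i^+$ with $d(x^+)\ge d$ would satisfy $\nu_{i+1}(x^+)\le\alpha$, and
then \eqref{eq:nu} would give $\alpha_i<\alpha$. So the fibers of $N_i^+\to V$
have dimension less than $d$. But infinitely many $N_i$ contain a point with
$d(x)=d$, contradicting Lemma \ref{lem:cycles}.
\end{proof}

\section{Special termination}\label{sect:special}

We use induction on the following statement.

\begin{itemize}
\item[$(\mathrm{E}_n)$] \emph{Over every base scheme, every klt sequence of
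steps in dimension at most $n$ terminates.}
\end{itemize}

We first recall adjunction. Let $(X,B)$ be dlt on an open set $U$, and let $S$
be the normalization of the closure of an lc center of $(U,B|_U)$. Choose a
crepant log resolution $(W,B_W)$ that is an isomorphism over the generic point
of this center, and let $S_W$ be the birational transform of the center.
Iterated residues give $(K_W+B_W)|_{S_W}=K_{S_W}+B_{S_W}$. Let $B_S$ be the
pushforward of $B_{S_W}$ to $S$. It does not depend on $W$, and the following
hold.
\begin{enumerate}[label=$(\alph*)$]
\item $K_S+B_S\sim_\QQ(K_X+B)|_S$, and $(S_W,B_{S_W})$ is crepant to $(S,B_S)$.
\item Over $U$, the coefficients of $B_S$ lie in a DCC subset of $[0,1]$ that
depends only on $\dim(X)$ and on a finite set containing the coefficients of
$B|_U$.
\item Over $U$, the pair $(S,B_S)$ is klt away from the smaller lc centers.
\end{enumerate}
Here $(a)$ and $(c)$ are read off on $W$. Statement $(b)$ follows by iterating
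Shokurov's formula for the different, which is a computation on excellent local
rings of dimension two \cite[\S\S3.3 and 4.1]{Kol13}.

The next proof follows that of Shokurov's special termination theorem; see
\cite{Fuj07}.

\begin{proposition}\label{prop:special}
Assume $(\mathrm{E}_{n-1})$. For a dlt sequence of steps in dimension at most
$n$, the pair $(X_i,B_i)$ is klt along $\Sigma_i$ for all $i\gg0$.
\end{proposition}

\begin{proof}
Let $U_i$ be as in Definition \ref{def:step}. By an lc center on $X_i$ we mean
the closure of an lc center of $(U_i,B_i|_{U_i})$. There are finitely many of
these. By Lemma \ref{lem:monotone}, those on $X_{i+1}$ correspond bijectively to
those on $X_i$ that are not contained in $\Sigma_i$. Dropping finitely many
steps, we may assume that no $\Sigma_i$ contains an lc center. This identifies
the lc centers on all the $X_i$, compatibly with inclusions.

Suppose that some lc center meets infinitely many $\Sigma_i$, and choose a
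minimal one. We may assume that the smaller centers meet no $\Sigma_i$. Let
$S_i$ be the normalization of the chosen center on $X_i$, and let $T_i$ be the
normalization of its image in $Y_i$. We obtain projective birational morphisms
\begin{equation}\label{eq:centers}
S_i\longrightarrow T_i\longleftarrow S_{i+1}
\end{equation}
that are isomorphisms away from the preimage of $P_i$. The divisors
$-(K_{S_i}+B_{S_i})$ and $K_{S_{i+1}}+B_{S_{i+1}}$ are ample over $T_i$.
Restricting the divisor $G$ of Lemma \ref{lem:monotone} to the transform of the
center on a common resolution, we see that
\begin{equation}\label{eq:restrict}
a(E,S_i,B_{S_i})\le a(E,S_{i+1},B_{S_{i+1}})
\end{equation}
for every divisor $E$ over $S_i$. The inequality is strict exactly when the
center of $E$ maps into $P_i$.

Let $S_i^\circ\subseteq S_i$ be the preimage of the complement in $U_i$ of the
smaller centers. It contains the preimage of $P_i$, and $(S_i,B_{S_i})$ is klt
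on it. Only finitely many divisors over $S_0^\circ$ have log discrepancy less
than $1$ (see \cite[Proposition 2.36]{KM98} and \cite[\S22]{LM}).

Suppose a prime divisor $E\subseteq S_{i+1}$ maps into $P_i$. Its center on
$S_0$ meets $S_0^\circ$, since all the maps are isomorphisms near
$S_0-S_0^\circ$. Moreover,
\[
a(E,S_0,B_{S_0})\le a(E,S_i,B_{S_i})<a(E,S_{i+1},B_{S_{i+1}})\le1 .
\]
So $E$ is one of finitely many divisors. For a fixed $E$, its coefficients in
$B_{S_{i+1}}$ at the indices $i$ where this happens are strictly decreasing, and
they lie in a DCC set by $(b)$. Hence, for $i\gg0$, no prime divisor on
$S_{i+1}$ maps into $P_i$.

For such $i$, the morphism $S_{i+1}\to T_i$ contracts no divisor, and
$B_{S_{i+1}}$ is the birational transform of $B_{S_i}$. Thus the diagrams
\eqref{eq:centers} form a klt sequence of steps in dimension at most $n-1$. By
$(\mathrm{E}_{n-1})$, they are eventually trivial, and then \eqref{eq:restrict}
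is an equality for all $E$. Every non-generic point of $S_i$ is the center of a
divisor, so no point of $S_i$ maps into $P_i$ for $i\gg0$. This contradicts the
choice of the center.
\end{proof}

\section{Termination over local rings and fields}\label{sect:local}

\begin{proposition}[cf.\ \cite{Bir07,MRC26}]\label{prop:local}
Assume $(\mathrm{E}_{n-1})$. Let $Z$ be a local integral base scheme of positive
dimension, and let $X_0\to Z$ be projective and surjective with
$\dim(X_0)\le n$. Then every klt sequence of steps over $Z$ starting from a pair
$(X_0,\Delta_0)$ terminates.
\end{proposition}

\begin{proof}
Suppose there is an infinite sequence of nontrivial steps, taking place in open
sets $U_i$ on which $(X_i,\Delta_i)$ is klt. Choose a nonzero element $g$ of the
maximal ideal, and let $H_i=\prdiv(g)$ on $X_i$. Our steps are also steps for
$(X_i,\Delta_i+tH_i)$, for every $t\in\QQ$.

\smallskip\noindent\textbf{Step 1.} \emph{Choosing the threshold.}
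For $x\in U_i$, let $t_i(x)=\lct_x(X_i,\Delta_i;H_i)$, with value $\infty$ off
$H_i$. The function $t_i$ is lower semicontinuous with finitely many values. Let
$c_i$ be its minimum on $\Sigma_i$. Since $\Sigma_i$ meets the closed fiber,
$c_i$ is a positive rational number. By Theorem \ref{thm:invariants}$(ii)$, the
$c_i$ satisfy the ACC.

The sequence $\gamma_k=\inf_{i\ge k}c_i$ is nondecreasing, and $\gamma_k=c_k$
whenever $\gamma_k<\gamma_{k+1}$. So it is eventually constant, and we may
assume that $\gamma_k=c$ for all $k$.

We claim that $c_i=c$ for infinitely many $i$. Otherwise $c_i>c$ for all
$i\ge k$, for some $k$. Let $c'$ be the least value of $t_k$ greater than $c$.
If $t_i$ has no value in $(c,c')$ and $c_i>c$, then $c_i\ge c'$. By Lemma
\ref{lem:monotone}, we then have $t_{i+1}\ge c'$ on $\Sigma_i^+$, so $t_{i+1}$
has no value in $(c,c')$ either. By induction $\gamma_k\ge c'$, which is a
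contradiction.

Put $B_i=\Delta_i+cH_i$, and replace $U_i$ by $\{t_i\ge c\}$. The sequence takes
place in these smaller open sets, and $(X_i,B_i)$ is lc on them. For infinitely
many $i$, it is not klt along $\Sigma_i$.

\smallskip\noindent\textbf{Step 2.} \emph{Constructing a dlt model.}
On any model, we write $H$ for the divisor of $g$. Take a log resolution
$W\to U_0$ of $B_0$, with crepant divisor $\sum b_jE_j$, where the sum includes
all exceptional divisors. Define $\Theta=\sum\theta_jE_j$ as follows. If $E_j$
is not exceptional or $b_j=1$, put $\theta_j=b_j$. Otherwise choose a rational
$\theta_j$ with $\max\{b_j,0\}<\theta_j<1$.

Then $(W,\Theta)$ is dlt. Since $(U_0,\Delta_0)$ is klt, we have
$\lfloor\Theta\rfloor\subseteq\Supp(H)\subseteq\Supp(\Theta)$. Hence
$(W,\Theta-\varepsilon H)$ is klt for a small rational $\varepsilon>0$. Apply
Proposition \ref{prop:scaling} to this pair with $Y=U=P=U_0$. Its steps are
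also steps for $(W,\Theta)$. By the negativity lemma, they contract the
effective exceptional divisor $\sum(\theta_j-b_j)E_j$. The result is a dlt pair
crepant to $(U_0,B_0)$.

Embed this model in a projective space over $U_0$, and normalize its closure
over $X_0$. We get a projective birational morphism $X_0'\to X_0$ with crepant
divisor $B_0'$ such that, over $U_0$,
\begin{equation}\label{eq:model}
(X'_0,B'_0)\ \text{is dlt}\qquad\text{and}\qquad
(X'_0,B'_0-\varepsilon H)\ \text{is klt}.
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{Lifting the sequence.}
Suppose we have a crepant model $(X_i',B_i')\to(X_i,B_i)$ satisfying
\eqref{eq:model} over $U_i$. Apply Proposition \ref{prop:scaling} to
$(X_i',B_i'-\varepsilon H)$ over $Y_i$, with $P=P_i$ and $U=f_i(U_i)$. By Lemma
\ref{lem:unique}, the output is a crepant model
$(X'_{i+1},B'_{i+1})\to(X_{i+1},B_{i+1})$. It again satisfies \eqref{eq:model},
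now over $U_{i+1}$. Together, these finite sequences form a dlt sequence of
steps over $Z$.

By Proposition \ref{prop:special}, for $i\gg0$ the map
$X_i'\dashrightarrow X'_{i+1}$ is an isomorphism near every point at which
$(X_i',B_i')$ is not klt. By Step 1, for infinitely many $i$ there is such a
point $x'$ over $\Sigma_i$. A divisor with center $\overline{\{x'\}}$ has the
same log discrepancy for $(X_i,B_i)$ and $(X_{i+1},B_{i+1})$. This contradicts
Lemma \ref{lem:monotone}.
\end{proof}

\begin{proposition}\label{prop:field}
Assume $(\mathrm{T}_n)$. Then every klt sequence of steps in dimension at most
$n$ over a field of characteristic zero terminates.
\end{proposition}

\begin{proof}
The sequence is defined over a countable subfield, which embeds in $\CC$. After
base change and passage to a connected component, we may work over $\CC$.
Suppose that infinitely many steps are nontrivial, and let $U_i$ be as in
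Definition \ref{def:step}.

Take a log resolution $W\to X_0$ with crepant divisor $\sum b_jE_j$, and let
$\Gamma$ be the sum of the terms with $0<b_j<1$. By \cite{BCHM10}, the minimal
model program with scaling for a $\QQ$-factorial klt pair terminates over any
birational base. Run it for $(W,\Gamma)$ over $X_0$. We obtain a projective
$\QQ$-factorial klt pair $(X_0',\Gamma_0)$, which is crepant to $(X_0,B_0)$ over
$U_0$ by the negativity lemma.

Given $(X'_i,\Gamma_i)\to X_i$, run the program over $Y_i$, and call the output
$(X'_{i+1},\Gamma_{i+1})$. The map $X'_{i+1}\dashrightarrow X_{i+1}$ is a
morphism over $Y_i-P_i$. It is a crepant morphism over $f_i(U_i)$ by Lemma
\ref{lem:unique}. By the same lemma, the program is nontrivial whenever
$P_i\ne\emptyset$. We thus obtain an infinite minimal model program for
$(X'_0,\Gamma_0)$. It contains only finitely many divisorial contractions,
contradicting $(\mathrm{T}_n)$.
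\end{proof}

\section{Proofs of Theorem \ref*{thm:main} and Corollary
\ref*{cor:analytic}}\label{sect:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove termination for arbitrary sequences of steps. We may replace $Z$ by the
image of $X$.

\smallskip\noindent\emph{The klt case.}
Assume $(\mathrm{E}_{m-1})$, and consider a klt sequence with $\dim(X)\le m$ and
$\dim(Z)>0$. The generic fiber has dimension at most $m-1$, so the sequence
terminates over the generic point of $Z$. It terminates over every other local
ring of $Z$ by Proposition \ref{prop:local}. Hence it terminates by Theorem
\ref{thm:localitysteps}.

Together with Proposition \ref{prop:field}, this shows that
$(\mathrm{E}_{m-1})$ and $(\mathrm{T}_m)$ imply $(\mathrm{E}_m)$. Since
$(\mathrm{E}_0)$ is trivial, $(\mathrm{T}_{n-1})$ implies $(\mathrm{E}_{n-1})$.
Taking $m=n$ in the previous paragraph, we see that klt sequences terminate in
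both cases $(i)$ and $(ii)$.

\smallskip\noindent\emph{The dlt case.}
By Proposition \ref{prop:special}, a dlt sequence becomes a klt sequence after
finitely many steps.

\smallskip\noindent\emph{The lc case.}
One can run the minimal model program for a $\QQ$-factorial dlt pair that is
projective over a base scheme. This follows from the cone and contraction
theorems and the existence of klt flips in \cite[\S\S11, 19, 20]{LM}, after
slightly decreasing the boundary at each step. On projective birational models
of $X$, every such program terminates by the dlt case.

Start with a log resolution of $(X,\Delta)$, with boundary the birational
transform of $\Delta$ plus the reduced exceptional divisor, and run the program
over $X$. By the negativity lemma, we get a crepant $\QQ$-factorial dlt model of
$(X,\Delta)$. Given a sequence of steps $X_i\to Y_i\leftarrow X_{i+1}$, continue
by running the program over $Y_0$, then over $Y_1$, and so on. By Lemma
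\ref{lem:unique}, the program over $Y_i$ ends with a crepant dlt model of
$X_{i+1}$, and it is nontrivial if the $i$th step is. The resulting dlt sequence
terminates, and hence so does the original one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:analytic}]
In the complex case, a compact set is covered by finitely many affinoid
semianalytic germs, and the germ at a point is itself affinoid. So in all cases
we may assume that $Z$ is affinoid. Then $\Spec(\cO(Z))$ is a base scheme.
Spaces projective over $Z$, and morphisms between them, are analytifications of
projective $\cO(Z)$-schemes and their morphisms. This correspondence respects
normality, dimension, ampleness, canonical sheaves and discrepancies
\cite[\S\S24--25]{LM}. Our sequence therefore comes from a sequence of steps of
lc pairs on each of the finitely many connected components of the algebraization
of $X$. If $\pi$ is not constant, then it is not constant on any nonempty open
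subset of the original irreducible space, so none of these components maps to a
point. We conclude by Theorem \ref{thm:main}.
\end{proof}

\end{document}
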